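\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\Th{\Theta}
\def\eps{\varepsilon}
\def\tilde{\widetilde}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Non-uniqueness for the diffusive $(MG)$ equations]{Non-uniqueness of Leray--Hopf solutions for the diffusive magneto-geostrophic equations}
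\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Leray--Hopf solutions of the unforced magneto-geostrophic equation on $\TT^3$, with diffusion $(-\Delta)^\gamma$, are not unique when $1/2<\gamma<5/4$. This covers the physical case $\gamma=1$, in which such solutions are known to be smooth for positive time. It also covers the whole range $1/2<\gamma<1$, in which smooth data give a locally well-posed problem. For each $0\le s<5/2-2\gamma$, a dense set of vertically odd $H^s$ data gives rise to a continuum of solutions. These are analytic in space for $t>0$, are continuous in $L^p$ for $p<3/(2\gamma-1)$, and satisfy the energy equality. The data contain infinitely many nested, unstably stratified layers, and convection in each layer is triggered by the buoyancy flux of the next smaller one.
\end{abstract}

\subjclass[2020]{35Q35, 35A02, 76W05, 76E06}
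\keywords{Magneto-geostrophic equation, Leray--Hopf solutions, non-uniqueness, convective instability, inverse cascade.}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Earth's magnetic field is maintained by convection in the liquid outer core. In Moffatt's reduced model of this process \cite{Moffatt}, the Coriolis, Lorentz and buoyancy forces balance the pressure gradient, so that the velocity and the induced magnetic field depend linearly on the buoyancy $\Th$. What remains is the magneto-geostrophic $(MG)$ equation
\begin{align}
\partial_t\Th+U\cdot\nabla\Th=-\kappa(-\Delta)^\gamma\Th,\qquad U=M[\Th],\qquad \nabla\cdot U=0. \label{eq:MG}
\end{align}
We consider it on $\TT^3=(\RR/2\pi\ZZ)^3$, with $\kappa>0$ and \emph{no source term}. The physical exponent is $\gamma=1$. In suitable units, $M$ is the Fourier multiplier with symbol
\begin{align}
M(k)=\frac{\big(k_2k_3|k|^2-\mu k_1k_2^2k_3,\ \ -k_1k_3|k|^2-\mu k_2^3k_3,\ \ \mu k_2^2(k_1^2+k_2^2)\big)}{k_3^2|k|^2+\mu^2k_2^4},\qquad k_3\neq0, \label{eq:M}
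\end{align}
where $\mu>0$ compares the Lorentz force with the Coriolis force. The model requires $\Th$ to have zero vertical mean. We work with functions that are odd in $x_3$, a property which implies this condition and is preserved by the evolution.

The symbol \eqref{eq:M} is even, and it is as large as $|k|$ where $k_3\sim1$ and $k_2^2\sim|k_1|$. In spite of this loss of a derivative, Friedlander and Vicol \cite{FV1,FV3} showed that for $\gamma=1$ every $L^2$ datum has a global Leray--Hopf solution, and that such solutions are smooth for $t>0$. In \cite{FV2} they proved that the forced stratification $\sin(mx_3)$ is unstable for small $\kappa$. Friedlander, Rusin and Vicol \cite{FRV} found that the same instability rules out a Lipschitz solution map when $\gamma<1/2$, whereas for $1/2<\gamma<1$ the equation is locally well-posed in $H^s$, $s>7/2-2\gamma$. We refer to \cite{FRVs} for a survey. These results leave open whether a finite energy datum determines its solution, even when $\gamma=1$. In particular, the global attractor in \cite{FS} is constructed in a framework which does not presuppose uniqueness. For $\kappa=0$, convex integration gives non-unique weak solutions \cite{Shv,IV}. That type of construction cannot apply to Leray--Hopf solutions with $\kappa>0$ and $\gamma=1$, since these are classical for $t>0$.

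In this paper we show that uniqueness fails. The symbol \eqref{eq:M} is homogeneous of degree zero, so \eqref{eq:MG} has the formal symmetry $\Th\mapsto L^{2\gamma-1}\Th(Lx,L^{2\gamma}t)$, whose critical spaces are $L^{3/(2\gamma-1)}$ and $\dot H^{5/2-2\gamma}$. The energy is supercritical exactly when $\gamma<5/4$. \emph{For every $\gamma\in(1/2,5/4)$, and in every Lebesgue or Sobolev space between $L^2$ and the critical one, a dense set of odd data gives rise to a continuum of Leray--Hopf solutions.} The critical space itself is excluded. The precise statement is Theorem~\ref{thm:main}. For the physical equation it applies to every $L^p$ with $2\le p<3$.

That instability of a scale invariant state should lead to non-uniqueness was proposed for the Navier--Stokes equations by Jia and \v Sver\'ak \cite{JS}. With a singular force this was carried out by Vishik \cite{Vishik} for Euler, by Albritton, Bru\'e and Colombo \cite{ABC} for Navier--Stokes, and in \cite{CFMS,MS} for the surface quasi-geostrophic equation. Without a force, non-unique Leray--Hopf solutions of Navier--Stokes were obtained by Hou, Wang and Yang \cite{HWY} with computer assistance, and by Hou, Qin, Song and Zhang \cite{HQSZ} through a cascade; see also \cite{LT} for the primitive equations. Lacunary data in which each scale controls the next larger one were used by Palasek \cite{Palasek} and by Coiculescu and Palasek \cite{CP}. We follow this general plan and, as in \cite{HQSZ}, we label solutions by a value prescribed at the end of the cascade.

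The mechanism itself rests on the sign of the vertical buoyancy flux: $\int U_3\Th\,dx\geq0$, because $M_3\geq0$. Our datum is a sum of concentric, unstably stratified layers with vertical frequencies $m_n=m_0\lambda^n$. Each layer amplifies perturbations by a large factor $G$ before it diffuses away. Seen from layer $n$, the convection in layer $n+1$ is an instantaneous upward transport of buoyancy at one point, that is, a vertical dipole. The sign of the flux prevents this dipole from vanishing. Its normalized strength $F_n$ obeys
\begin{align}
F_n\approx\lambda^{2\gamma-5}\,\Phi\,F_{n+1}^2,\qquad \Phi\approx G^2. \label{eq:rec}
\end{align}
This recursion has a positive fixed point, which attracts as $n$ increases. Thus $F_0$ may be prescribed freely, and the initial datum carries no trace of the choice.

There are two main difficulties. First, the errors in \eqref{eq:rec} are amplified along with the signal, while $\lambda$ can only be a small power of $G$. We therefore need a stratification for which the dipole grows at almost the largest possible rate. Second, the fastest growing modes lie in the region where $M$ is unbounded. We handle this with pointwise bounds in frequency, which only use the local integrability of $M$.

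In section~\ref{sec:prelim} we set up the equation in Fourier variables, prove a bilinear estimate, and introduce the vertical profile. In section~\ref{sec:main} we state and prove the main theorem, treating first the linearized equation and then the non-linear transfer between layers. Appendix~\ref{sec:app} contains the construction of the profile and the lower bound on $\Phi$.

\section{Preliminaries}\label{sec:prelim}

From now on ``odd'' means odd in $x_3$.

\begin{definition}[\bf Leray--Hopf solution]
Let $\gamma>1/2$, and let $\Th_0\in L^2(\TT^3)$ be odd. An odd function $\Th\in L^\infty(0,T;L^2)\cap L^2(0,T;H^\gamma)$ is a \emph{Leray--Hopf solution} of \eqref{eq:MG} with datum $\Th_0$ if, for all $t\in(0,T)$ and $\varphi\in C^\infty(\TT^3)$,
\begin{gather}
\int(\Th(t)-\Th_0)\varphi\,dx+\int_0^t\!\!\int\big(\kappa\Th(-\Delta)^\gamma\varphi-\Th\,U\cdot\nabla\varphi\big)dx\,ds=0,\notag\\
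\|\Th(t)\|_{L^2}^2+2\kappa\int_0^t\|(-\Delta)^{\gamma/2}\Th\|_{L^2}^2ds\leq\|\Th_0\|_{L^2}^2. \label{eq:energy}
\end{gather}
The non-linear term is understood as a pairing of $H^{1/2}$ with $H^{-1/2}$.
\end{definition}

After rescaling $\Th$ and $t$ we may take $\kappa=1$. We write $\alpha=2\gamma\in(1,5/2)$, $k=(k_h,k_3)$ and $\jb x=\max\{1,|x|\}$, and we fix exponents
\begin{align*}
\max\{1,3-\alpha\}<q<\min\{2,6-2\alpha\},\qquad 0<\nu<\min\{\alpha-1,1-q/2\}.
\end{align*}
In particular $\nu<1/2$. The function $\Th=i\sum_ku(k,t)e^{ik\cdot x}$ is real and odd if and only if
\begin{align}
u(-k)=-\overline{u(k)},\qquad u(k_h,-k_3)=-u(k). \label{eq:sym}
\end{align}
Such sequences vanish for $k_3=0$, and we omit these frequencies from all sums. Equation \eqref{eq:MG} becomes
\begin{align}
\partial_tu+|k|^\alpha u=B(u,u),\qquad B(u,v)=k\cdot J(u,v),\qquad J(u,v)(k)=\sum_lM(l)u(l)v(k-l). \label{eq:F}
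\end{align}
The symbol $M$ is even, $M_h$ is odd in $k_3$, and $M_3$ is even in each variable. Hence $B$ preserves \eqref{eq:sym}, and
\begin{align}
J(u,u)(0)=-e_3\sum_lM_3(l)|u(l)|^2. \label{eq:J0}
\end{align}
Incompressibility gives $k\cdot M(l)=(k-l)\cdot M(l)$.

\begin{proposition}[\bf Symbol bounds]
Let $p_\rho(x)=\rho/(\rho^2+x^2)$ and $\rho(\xi_h)=\mu\xi_2^2/|\xi_h|$. For $\xi\in\RR^3$ with $\xi_3\neq0$,
\begin{gather}
|M|\leq C\min\Big\{\frac{|\xi|}{|\xi_3|},\frac{|\xi|^2}{\xi_2^2}\Big\},\qquad|\nabla M|\leq\frac{C|\xi|}{\xi_3^2},\qquad|\nabla_hM_3|\leq\frac{CM_3}{|\xi_2|}, \label{eq:M1}\\
0\leq M_3\leq\min\big\{|\xi_h|\,p_{\rho(\xi_h)}(\xi_3),\ \mu\xi_2^2|\xi_h|^2\xi_3^{-4}\big\}. \label{eq:M2}
\end{gather}
On the lattice, for $L\geq1$,
\begin{align}
\sum_{k_3}M_3(k)\leq\pi|k_h|,\qquad\sum_{l_3:\,|l|\leq L}\frac{|M(l)|}{|l|}\leq\frac{CL^\nu}{\jb{l_2}^{\nu}},\qquad\sum_{|l|\leq L}|M(l)|\leq CL^3. \label{eq:M3}
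\end{align}
Moreover, for $0\leq q'\leq q$ and $y,y'\in\ZZ^2$,
\begin{align}
\sum_{|l_h-y|\leq L}\jb{l_2}^{-\nu}\jb{l_h-y'}^{-q'}\leq CL^{2-\nu-q'}. \label{eq:disc}
\end{align}
\end{proposition}

\begin{proof}
Let $D$ be the denominator in \eqref{eq:M}. The numerator is at most $C|\xi|^2\sqrt D$, and its gradient is at most $C|\xi|^3$. Also $|\nabla D|\leq C|\xi|\sqrt D$ and $|\nabla_hD|\leq CD/|\xi_2|$. This gives \eqref{eq:M1}. The bounds $D\geq\xi_3^2|\xi_h|^2+\mu^2\xi_2^4$ and $D\geq\xi_3^4$ give \eqref{eq:M2}. Estimate \eqref{eq:disc} follows from H\"older's inequality, since $\nu+q/2<1$.

The first bound in \eqref{eq:M3} holds because $p_\rho$ decreases in $|x|$ and has integral $\pi$. By \eqref{eq:M1} and $|l_3|\geq1$ we have $|M(l)|\leq C(|l|/|l_3|)^{1-\nu/2}(|l|/\jb{l_2})^{\nu}$. Summing in $l_3$ gives the second bound, and then \eqref{eq:disc} gives the third.
\end{proof}

Let $0<\delta<1/10$ and $0<T\leq\infty$. We define
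\begin{align*}
w(k,t)=\jb{k_h}^{\alpha-3}|k|^{-1}e^{-\delta t^{1/\alpha}|k|},\qquad\tilde v(k,t)=e^{\delta t^{1/\alpha}|k|}|v(k,t)|.
\end{align*}
Let $X$ be the space of measurable functions on $\ZZ^3\times(0,T)$ which satisfy \eqref{eq:sym} and have $\|v\|=\operatorname{ess\,sup}|v|/w<\infty$. This is an anisotropic version of the spaces used in \cite{LJS,LR}. We set
\begin{align*}
\cH h(k,t)=\int_0^te^{-(t-s)|k|^\alpha}h(k,s)\,ds,\qquad Q(u,v)=\cH B(u,v).
\end{align*}
Since $t^{1/\alpha}\leq s^{1/\alpha}+(t-s)^{1/\alpha}$ and $x\leq1+x^\alpha$, we have
\begin{align}
\tilde{\cH h}(k,t)\leq e^\delta\int_0^te^{-(1-\delta)(t-s)|k|^\alpha}\tilde h(k,s)\,ds. \label{eq:heat}
\end{align}

\begin{proposition}[\bf Bilinear estimate]\label{prop:bil}
We have $\|Q(u,v)\|\leq C\|u\|\|v\|$, with $C$ independent of $T$.
\end{proposition}

\begin{proof}
Let $j=k-l$. Then $|k\cdot M(l)|\leq2|j||M(l)|\min\{1,|k|/|l|\}$. The larger of $\jb{l_h}$ and $\jb{j_h}$ is at least $\jb{k_h}/2$, so
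\begin{align*}
\jb{l_h}^{\alpha-3}\jb{j_h}^{\alpha-3}\leq C\jb{k_h}^{2\alpha-6+q}\big(\jb{l_h}^{-q}+\jb{j_h}^{-q}\big).
\end{align*}
We apply \eqref{eq:M3} and \eqref{eq:disc} on each dyadic shell $|l|\sim L$. Since $0<2-q<1$ and $q>3-\alpha$, we obtain
\begin{align*}
\tilde{B(u,v)}\leq C\|u\|\|v\|\jb{k_h}^{2\alpha-6+q}\sum_L\min\{1,|k|/L\}L^{2-q}\leq C\|u\|\|v\|\jb{k_h}^{\alpha-3}|k|^{\alpha-1}.
\end{align*}
The claim now follows from \eqref{eq:heat}.
\end{proof}

The last ingredient is the vertical profile of the layers. Part (i) below will bound the growth of all perturbations. Part (ii) will show that an odd perturbation almost attains this bound. The proof is given in Appendix~\ref{sec:app}.

\begin{proposition}[\bf The profile]\label{prop:profile}
There is an even function $0\leq g\in C_c^\infty(\RR)$, supported in $\{1\leq|x|\leq1+\delta\}$, with the following properties. Let $\cL_\rho f=p_\rho^{1/2}\,g*(p_\rho^{1/2}f)$, acting on $L^2(\RR)$.
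\begin{itemize}
\item[(i)] We have $\|\cL_\rho\|\leq1$ for all $\rho>0$. There are functions $V_\rho$ on $\RR$ with
\begin{align}
1\leq V_\rho\leq C,\qquad|V_\rho'|\leq C,\qquad g*(p_\rho V_\rho)\leq(1+\delta)V_\rho, \label{eq:V}
\end{align}
where $C=C(\delta)$, and $\rho\mapsto V_\rho\in L^\infty$ is uniformly continuous on $(0,\infty)$.
\item[(ii)] There are $\rho_*>0$ and an odd unit vector $f\in L^2(\RR)$ with $\langle\cL_{\rho_*}f,f\rangle\geq1-\delta$.
\end{itemize}
\end{proposition}

\section{The regime $1/2<\gamma<5/4$: non-uniqueness results}\label{sec:main}

The following theorem is the main result of the paper.

\begin{theorem}[\bf Non-uniqueness of Leray--Hopf solutions]\label{thm:main}
Let $1/2<\gamma<5/4$, $\kappa,\mu>0$, and $0\leq s<5/2-2\gamma$. In the space of odd functions in $H^s(\TT^3)$ there is a dense set of data $\Th_0$, smooth away from the origin, with the following property. For some $T>0$, the unforced equation \eqref{eq:MG} has a continuum of distinct Leray--Hopf solutions on $[0,T)$ with datum $\Th_0$. Each of them is real-analytic in $x$ for $t>0$, satisfies \eqref{eq:energy} with equality, and belongs to
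\begin{align*}
C([0,T);L^p(\TT^3))\qquad\mbox{for all }\ 2\leq p<\frac3{2\gamma-1}.
\end{align*}
Moreover, there are such data of arbitrarily small $H^s$ norm for which $T=\infty$.
\end{theorem}

\begin{corollary}[\bf No continuous solution map]\label{cor}
Let $1/2<\gamma<5/4$ and $2\leq p<3/(2\gamma-1)$. For a dense set of odd $\Th_0\in L^p$, there are $T'>0$ and two sequences of analytic data, both converging to $\Th_0$ in $L^p$, whose classical solutions converge in $C([0,T'];L^p)$ to different limits.
\end{corollary}

\begin{remark}
Our data obey the scale invariant bound $|\widehat\Th_0(k)|\leq K|k|^{2\gamma-4}$ with $K$ large. When $K$ is small, Proposition~\ref{prop:bil} and Picard iteration give a global solution which is unique in a small ball of $X$. We do not prove that all Leray--Hopf solutions coincide for data in $L^{3/(2\gamma-1)}$, and we make no claim about bounded data.
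\end{remark}

\subsection{The initial datum}

The growth produced by one layer is governed by
\begin{align}
\Gamma=\max_{y,t>0}\big(y(1-e^{-t})-y^\alpha t\big)>0. \label{eq:Gamma}
\end{align}
The maximum over $y$ tends to zero as $t\to0$ and as $t\to\infty$, so $\Gamma$ is attained at some $(y_*,t_*)$. Fix $0<s_0<\min\{t_*,1/8\}$ such that $s_0\max_{y>0}(2y-y^\alpha/2)\leq\Gamma/8$, and let $\vartheta=1-e^{-s_0}<1/8$. These numbers depend only on $\alpha$.

Let $\Th_*$ be an odd trigonometric polynomial. We choose, in this order, $\delta$ small, $R$ large, $\eps$ small, and $m_0$ large. We put
\begin{align*}
N=R^{\alpha/(\alpha-1)},\qquad G=e^{N\Gamma},\qquad H=G^\delta,\qquad\lambda=G^{\vartheta/5},\qquad m_n=m_0\lambda^n\quad(n\geq0).
\end{align*}
If $\Th_*=0$ we take $T=\infty$. Otherwise we define $T$ by $T^{1-1/\alpha}=\eps^\alpha$. The only conditions on $m_0$ are $m_0\geq1/\eps$ and $4H^4m_0^{-\alpha}\leq T$.

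We use the following conventions.
\begin{itemize}
\item Constants $C$ may depend on $\alpha,\mu,\delta$. The constant in $O(\delta)$ depends only on $\alpha$.
\item The letter $P$ denotes a quantity $G^{O(\delta)}\geq1$ which may change from line to line. For large $R$ it absorbs $C$ and fixed powers of $R$ and $H$. It occurs finitely many times, and we fix $\delta$ so small that always $P\leq\lambda^{\nu/4}$.
\item The symbol $o(1)$ denotes a quantity which tends to zero as $\eps\to0$, for fixed $\delta,R,\Th_*$, uniformly in $m_0$ and $n$.
\end{itemize}

Let $\chi\geq0$ be smooth and radial on $\RR^2$, supported in the unit disc, and equal to $1$ on the disc of radius $1/2$. Let $\chi_n$ be the probability measure on $\ZZ^2$ proportional to $\chi(\cdot/\eps m_n)$, so that $\chi_n\leq C(\eps m_n)^{-2}$. Considering separately $|k_h|\geq2\eps m_n$ and $|k_h|<2\eps m_n$, and using \eqref{eq:disc}, we find
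\begin{align}
\chi_n*\jb{\cdot}^{\alpha-3}\leq C\jb{\cdot}^{\alpha-3},\qquad\sum_{l_h}\chi_n(k_h-l_h)\frac{\jb{l_h}^{\alpha-3}}{\jb{l_2}^{\nu}}\leq C\frac{\jb{k_h}^{\alpha-3}}{(\eps m_n)^{\nu}}. \label{eq:avg}
\end{align}
The layers are the solutions of the fractional heat equation given by
\begin{align*}
b_n(k,t)=Rm_n^{\alpha-1}\,\frac{g(k_3/m_n)}{k_3}\,\chi_n(k_h)\,e^{-t|k|^\alpha},\qquad b=\sum_{n\geq0}b_n,
\end{align*}
and the initial datum is
\begin{align}
\Th_0=\Th_*+i\sum_kb(k,0)e^{ik\cdot x}. \label{eq:datum}
\end{align}
We have $|b(k,0)|\leq CR\eps^{-2}|k|^{\alpha-4}{\bf1}_{|k|\geq m_0}$. Hence $\Th_0\to\Th_*$ in $H^s$ as $m_0\to\infty$, for $s<5/2-\alpha$. By Poisson summation, $\Th_0$ is smooth away from the origin.

Let $b_*=-i\widehat\Th_*e^{-t|k|^\alpha}$. Then $u=b_*+b+v$ solves \eqref{eq:F} with this datum if $v=Q(u,u)$. We write this equation as
\begin{align}
v=\cH\cA v+Q(v,v)+\cR(v), \label{eq:v}
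\end{align}
which defines $\cR$. Here $\cA=\sum_n\cA_n$ describes the vertical advection of the layers:
\begin{align*}
\cA_nv(k,t)=\sum_jj_3b_n(j,t)\,M_3(k-j)v(k-j,t).
\end{align*}
We abbreviate $d_n(t)=m_n^{\alpha-1}e^{-(1-\delta)tm_n^\alpha}$. Since $\nu<\alpha-1$,
\begin{align}
\sum_n\Big(1+\frac{|k|}{m_n}\Big)^\nu\int_0^tm_n^{\alpha-1}e^{-\frac14(t-s)|k|^\alpha-\frac14sm_n^\alpha}ds\leq C\sum_n\Big(1+\frac{|k|}{m_n}\Big)^\nu\frac{m_n^{\alpha-1}}{(m_n+|k|)^{\alpha}}\leq\frac C{|k|}. \label{eq:levels}
\end{align}

\begin{lemma}\label{lem:R}
If $\|v\|\leq1$, then $\|\cR(v)\|=o(1)$.
\end{lemma}

\begin{proof}
We have $\tilde b_n(j,t)\leq CRm_n^{-1}d_n(t)\chi_n(j_h)$. On the support of $b_n$ we have $m_n\leq|j_3|\leq2m_n$ and $|j_h|\leq\eps m_n$, and therefore $|M_h(j)|\leq C\eps$ and $M_3(j)\leq C\eps^4$. By \eqref{eq:avg},
\begin{align*}
\tilde{B(b_n,v)}\leq CR\,\eps\,d_n\jb{k_h}^{\alpha-3}.
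\end{align*}
The difference $h=B(v,b_n)-\cA_nv$ equals $\sum_{l+j=k}j_h\cdot M_h(l)v(l)b_n(j)$. In this sum $|l|\leq|k|+3m_n$, so \eqref{eq:M3} and \eqref{eq:avg} give
\begin{align*}
\tilde h\leq CR\,\eps^{1-\nu}d_n\jb{k_h}^{\alpha-3}(1+|k|/m_n)^\nu.
\end{align*}
If both $l$ and $j$ lie in the support of $b$, then $|j\cdot M(l)|\leq C\eps^2|j|$. For $n'\leq n$ we have $\chi_n*\chi_{n'}\leq C(\eps m_n)^{1-\alpha}\jb\cdot^{\alpha-3}$, and $\sum_{n'\leq n}d_{n'}\leq Cm_n^{\alpha-1}$. Thus
\begin{align*}
\sum_{n'\leq n}\Big(\tilde{B(b_n,b_{n'})}+\tilde{B(b_{n'},b_n)}\Big)\leq CR^2\eps^{3-\alpha}d_n\jb{k_h}^{\alpha-3}.
\end{align*}
By \eqref{eq:heat} and \eqref{eq:levels}, all these terms contribute $o(1)$ to $\|\cR(v)\|$.

Finally, $b_*$ has finite support. Hence $\tilde{B(b_*,f)}+\tilde{B(f,b_*)}\leq C(\Th_*)\jb{k_h}^{\alpha-3}\|f\|$, and so $\|Q(b_*,f)\|+\|Q(f,b_*)\|\leq C(\Th_*)\eps^\alpha\|f\|$ by the choice of $T$. Since $\|b\|\leq CR\eps^{1-\alpha}$, the terms containing $b_*$ are $o(1)$ as well.
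\end{proof}

\subsection{Linear estimates}

By the \emph{variables of level $n$} we mean that $k$ is replaced by $\xi=k/m_n$, time is multiplied by $m_n^\alpha$ and still called $t$, and elements of $X$ are multiplied by $m_n^{4-\alpha}$. For $k_h\neq0$ the weight becomes $w=|\xi_h|^{\alpha-3}|\xi|^{-1}e^{-\delta t^{1/\alpha}|\xi|}$. Sums become Riemann sums of mesh $1/m_n$, which we denote by $\sum'$. We write $r=|\xi_h|$. In these variables, layer $n$ is active in the regions
\begin{align*}
\cD_n'=\{H^{-1}\leq r\leq H,\ s_0\leq t\leq H^4\}\ \subset\ \cD_n=\{(2H)^{-1}\leq r\leq2H,\ s_0\leq t\leq2H^4\}.
\end{align*}
In the original variables the $\cD_n$ occupy disjoint time intervals in $(0,T)$. Let $\cD=\bigcup\cD_n$ and $\cD'=\bigcup\cD_n'$.

The operator $\cA$ sees $v$ only through $M_3v$, and it barely changes horizontal frequencies. This reduces the linear problem to a scalar inequality. For $k_h\neq0$ let $n(k_h)$ be an index minimizing $|\log(|k_h|/m_n)|$. If $k_2\neq0$, put $V(k)=V_{\rho(k_h/m)}(k_3/m)$ with $m=m_{n(k_h)}$. If $k_2=0$, then $M_3(k)=0$ and we put $V(k)=1$. Define
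\begin{align*}
Z_v(k_h,t)=\jb{k_h}^{3-\alpha}\sum_{k_3}M_3(k)V(k)\tilde v(k,t),\qquad\Pi_nZ=\jb\cdot^{3-\alpha}\chi_n*\big(\jb\cdot^{\alpha-3}Z\big).
\end{align*}
By \eqref{eq:M3} and \eqref{eq:avg} we have $Z_v\leq C\|v\|$ and $\Pi_nZ\leq C\sup Z$. The definition of $\cA_n$ gives
\begin{align}
\tilde{\cA_nv}(k)\leq e^\delta Rd_n\sum_l\chi_n(k_h-l_h)\,g\Big(\frac{k_3-l_3}{m_n}\Big)M_3(l)\tilde v(l)\leq CRd_n\jb{k_h}^{\alpha-3}\,\Pi_nZ_v(k_h). \label{eq:Apt}
\end{align}

To estimate $Z_{\cH\cA_nv}$ we need the sum $I=\sum_{k_3}M_3(k)V(k)g((k_3-l_3)/m_n)$. It is always at most $C|k_h|$. Suppose that $(9H)^{-1}\leq|k_h|/m_n\leq9H$, $|l_h-k_h|\leq\eps m_n$, and $k_2l_2\neq0$. Then $n(k_h)=n(l_h)=n$. Let $\rho=\rho(k_h/m_n)$. Using \eqref{eq:M2}, the monotonicity of $p_\rho$ in $|x|$, and Proposition~\ref{prop:profile}(i), we get
\begin{align*}
I\leq|k_h|\Big(g*(p_\rho V_\rho)(l_3/m_n)+C/m_n\Big)\leq(1+\delta+o(1))\,|k_h|\,V(l).
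\end{align*}
Together with \eqref{eq:heat} and \eqref{eq:Apt}, this yields
\begin{align}
Z_{\cH\cA_nv}\leq\cK_nZ_v,\qquad\cK_nZ(k_h,t):=\int_0^te^{-(1-\delta)(t-s)|k_h|^\alpha}a_n(k_h,s)\,\Pi_nZ(k_h,s)\,ds. \label{eq:K}
\end{align}
Here $a_n(k_h,s)=c(|k_h|/m_n)R|k_h|d_n(s)$. The function $c$ is continuous and satisfies $1\leq c\leq C$. It equals $e^{2\delta}(1+2\delta)$ on $[(8H)^{-1},8H]$, and is constant outside $[(9H)^{-1},9H]$.

Let $a=\sum_na_n$, and define the amplification factors
\begin{align*}
\cE(k_h;s,t)=\exp\int_s^t\big(a(k_h,t')-(1-\delta)|k_h|^\alpha\big)dt',\qquad\cG=e^{\delta(t-s)|k_h|^\alpha}\cE.
\end{align*}
In the variables of level $n$, the factor due to layer $n$ alone is
\begin{align*}
E(r;s,t)=\exp\int_s^t\big(c(r)Rre^{-(1-\delta)t'}-(1-\delta)r^\alpha\big)dt'.
\end{align*}
Note that $e^{-(1-\delta)(t-s)r^\alpha}\leq E\leq\cE$, and that $E$ and $\cE$ are multiplicative over adjacent time intervals. In the same variables the other layers satisfy
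\begin{align}
\int_0^\infty\sum_{n'>n}a_{n'}\,dt\leq CRr\lambda^{-1},\qquad\sum_{n'<n}a_{n'}\leq CRr\lambda^{1-\alpha}. \label{eq:others}
\end{align}

\begin{lemma}\label{lem:gain}
We have $\int_0^te^{-\delta(t-s)|k_h|^\alpha}a(k_h,s)\,ds\leq P$. In the variables of level $n(k_h)$,
\begin{align*}
\cG\leq PG\ \mbox{ always},\qquad\cG\leq PG^{1-\vartheta}\ \mbox{ if }s\geq s_0,\qquad\cG\leq CG^{1/8}\ \mbox{ if }(k_h,t)\notin\cD'.
\end{align*}
\end{lemma}

\begin{proof}
Let $n=n(k_h)$. Then $r\leq\lambda^{1/2}$, and $r\geq\lambda^{-1/2}$ unless $n=0$. So the two sums in \eqref{eq:others} are bounded by $1$ and by $\delta r^\alpha$, respectively, and
\begin{align*}
\log\cG\leq1+\Psi,\qquad\Psi=\int_s^t\big(a_n-(1-3\delta)r^\alpha\big)dt'.
\end{align*}
Furthermore $\int_0^\infty a_n\leq CRr$, and $a_n\leq\delta r^\alpha$ if $r\geq H$. This proves the first claim. It also shows that $\Psi\leq1$ unless $H^{-1}\leq r\leq H$.

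In that range we write $r=yR^{1/(\alpha-1)}$ and $\sigma=(1-\delta)(t-s)$. Then
\begin{align*}
\Psi=N\Big((1+O(\delta))e^{-(1-\delta)s}\,y(1-e^{-\sigma})-(1+O(\delta))\,y^\alpha\sigma\Big).
\end{align*}
Rescaling $y$ in \eqref{eq:Gamma} gives
\begin{align*}
\Psi\leq(1+O(\delta))N\Gamma e^{-(1-\delta)s\alpha/(\alpha-1)}\leq(1+O(\delta))N\Gamma e^{-s},
\end{align*}
which proves the first two bounds on $\cG$. If $t\leq s_0$, then $\Psi\leq N\Gamma/8$ by the choice of $s_0$. If $t\geq H^4$ and $s\geq H$, then $\Psi\leq CRHe^{-H/2}\leq1$. If $t\geq H^4$ and $s\leq H$, then $\Psi\leq CRH-H^{4-\alpha}/4\leq0$.
\end{proof}

Let $\tau=2H^4\lambda^{-\alpha}$. In the variables of level $n$, this is the time at which $\cD_{n+1}$ ends.

\begin{proposition}[\bf The linearized equation]\label{prop:lin}
For $f\in X$, the series $\cS f=\sum_{j\geq0}(\cH\cA)^jf$ converges in $X$, and gives the unique solution in $X$ of $v=f+\cH\cA v$. It has the following properties.
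\begin{itemize}
\item[(i)] $|\cS f|\leq P\|f\|\,(G^{1/8}+G{\bf1}_{\cD})\,w$.
\item[(ii)] Suppose that in the variables of level $n$, for $(4H)^{-1}\leq r\leq4H$ and $t\leq2H^4$,
\begin{align*}
Z_f\leq z_1+z_2{\bf1}_{t\geq s_0}+z_3{\bf1}_{t\leq\tau}+z_4E(r;0,t)
\end{align*}
with constants $z_i\geq0$. Then on $\cD_n$ we have
\begin{align*}
|\cS f-f|\leq\Big(PG\big(z_1+G^{-\vartheta}z_2+\lambda^{-1}z_3+z_4\big)+o(1)\|f\|\Big)w.
\end{align*}
\end{itemize}
\end{proposition}

\begin{proof}
Let $\cK=\sum_n\cK_n$. Let $\bar\cK$ be the same operator with every $\Pi_n$ replaced by the identity. Solving a scalar linear ODE, we find
\begin{align*}
\sum_{j\geq1}\bar\cK^jZ=\int_0^t\cE(k_h;s,t)\,a(k_h,s)Z(k_h,s)\,ds.
\end{align*}
By Lemma~\ref{lem:gain}, the function $Y=\sum_{j\geq0}\bar\cK^j1$ satisfies $1\leq Y\leq PG$. Since $\bar\cK Y=Y-1\leq(1-1/(PG))Y$, the norms of $\bar\cK^j$ on $L^\infty$ decay geometrically, uniformly in $\eps$ and $m_0$.

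We now compare $\cK$ with $\bar\cK$. Call the level $n$ \emph{far} from $k_h$ if $m_n>\eps^{-1/2}|k_h|$. The far levels have $\sum\int_0^\infty a_n\leq CR\sqrt\eps$. For the other levels and $Z\geq0$,
\begin{align}
\Pi_nZ(k_h)\leq(1+o(1))\sup\big\{Z(l_h):|l_h-k_h|\leq\sqrt\eps\,|k_h|\big\}. \label{eq:near}
\end{align}
If $|k_h|$ is multiplied by $1+o(1)$, the kernel of $\bar\cK$ changes by at most $o(1)e^{-\delta(t-s)|k_h|^\alpha}a(k_h,s)$, whose integral in $s$ is $o(1)$. Let $Z^*(k_h,t)$ be the supremum of $Z(l_h,t)$ over $|l_h-k_h|\leq|k_h|/\lambda$. By induction we obtain, for each fixed $j$,
\begin{align*}
\cK^jZ\leq\bar\cK^jZ^*+o(1)\sup Z.
\end{align*}
Therefore a fixed power of $\cK$ has norm at most $1/2$ for small $\eps$, and $\sum\cK^j$ converges uniformly in $\eps$ and $m_0$.

By \eqref{eq:heat}, \eqref{eq:Apt} and \eqref{eq:levels},
\begin{align}
|\cH\cA v|(k,t)\leq P\,w(k,t)\sup_{n,\,s\leq t}e^{-\frac12(t-s)|k|^\alpha-\frac12sm_n^\alpha}\,\Pi_nZ_v(k_h,s). \label{eq:pt}
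\end{align}
With \eqref{eq:K}, this gives $\|(\cH\cA)^{j+1}f\|\leq P\sup\cK^jZ_f$. Hence the series defining $v=\cS f$ converges in operator norm, and
\begin{align}
Z_v\leq Z_f+\int_0^t\cE(k_h;s,t)\,a(k_h,s)Z_f^*(k_h,s)\,ds+o(1)\|f\|. \label{eq:res}
\end{align}

We turn to (i). Lemma~\ref{lem:gain} and \eqref{eq:res} give $Z_v\leq P\|f\|(G^{1/8}+G{\bf1}_{\cD'})$, which by \eqref{eq:pt} suffices on $\cD$. Let $(k,t)\notin\cD$, and suppose that a point $(l_h,s)\in\cD'_{n'}$ contributes to $\Pi_nZ_v(k_h,s)$. We claim that the exponential in \eqref{eq:pt} is then at most $1/G$. If $n$ is far from $k_h$, then $|l_h|\leq2\sqrt\eps\,m_n$ and $s|l_h|^\alpha\geq s_0H^{-\alpha}$, so the exponential is $o(1)$. Otherwise $|l_h-k_h|\leq\sqrt\eps|k_h|$. Then $(k,t)\notin\cD_{n'}$ forces $t>2H^4$ in the variables of level $n'$, and $(t-s)|\xi|^\alpha\geq H^{4-\alpha}/C\geq2\log G$. This proves (i).

For (ii) we use the variables of level $n$. Let $(\xi,t)\in\cD_n$ and $\ell=\lambda^{n'-n}$. The integral
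\begin{align*}
\int_0^te^{-(1-\delta)(t-s)|\xi|^\alpha}\ell^{\alpha-1}e^{-(1-\delta)s\ell^\alpha}ds
\end{align*}
is at most $C\ell^{\alpha-1}|\xi|^{-\alpha}$. For $\ell>1$ it is also at most $C\ell^{-1}|\xi|^{-\alpha}$, as one sees by splitting at $s=s_0/2$. So \eqref{eq:Apt} gives, for every $v\in X$,
\begin{align}
|\cH\cA_{n'}v|\leq P\lambda^{-\nu|n'-n|}\,w\,\sup_{s\leq t}\Pi_{n'}Z_v(k_h,s)\qquad\mbox{on }\cD_n. \label{eq:pt2}
\end{align}
For $v=\cS f$, the far levels contribute $o(1)\|f\|w$ in total. By \eqref{eq:near}, it remains to bound $Z_v$ for $(3H)^{-1}\leq r\leq3H$ and $t\leq2H^4$, and we do this with \eqref{eq:res}. The terms with $z_1$ and $z_2$ are covered by Lemma~\ref{lem:gain}. For $z_3$ we use $\cE\leq PG$ and $\int_0^\tau a\leq P/\lambda$, which follows from \eqref{eq:others}. For $z_4$ we note that $|\partial_r\log E|\leq P$ in the relevant range, so that $E^*\leq2E$, and that $\cE(s,t)E(0,s)\leq\cE(0,t)\leq PG$ and $\int_0^{2H^4}a\leq P$.
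\end{proof}

\subsection{The linear response to a dipole}

Choose smooth cutoffs $0\leq\varphi_1,\varphi_2\leq1$. The first equals $1$ on $[(4H)^{-1},4H]$, is supported in $[(8H)^{-1},8H]$, and has $|\varphi_1'|\leq CH$. The second is a fixed even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $g_t(x)=g(x)e^{-t|x|^\alpha}$. For $\xi\in\RR^3$ we define $W$ by
\begin{align}
\partial_tW+|\xi|^\alpha W=R\,g_t*(M_3W),\qquad W(\xi,0)=-\xi_3\,\varphi_1(|\xi_h|)\,\varphi_2(\xi_3/\lambda), \label{eq:W}
\end{align}
where the convolution is in $\xi_3$. For each $\xi_h$ this is solved by iteration, and the solution is real, odd in $\xi_3$, and decays faster than any exponential. Let $W^0=e^{-t|\xi|^\alpha}W(\xi,0)$.

We denote by $W_n$ and $W_n^0$ the elements of $X$ which, in the variables of level $n$, equal $W$ and $W^0$ for $t\leq2H^4$ and vanish afterwards. For $(9H)^{-1}\leq r\leq9H$, estimate \eqref{eq:M2} gives
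\begin{align}
\int M_3\jb\xi^2d\xi_3+{\sum_{\xi_3}}'M_3\jb\xi^2\leq P,\qquad\int|\xi_3|M_3\,d\xi_3\leq P|\xi_2|. \label{eq:mom}
\end{align}
For the second bound, note that the region $|\xi_3|\leq1$ contributes at most $\mu\xi_2^2\log(1+\rho(\xi_h)^{-2})$.

\begin{lemma}\label{lem:W}
Let $t\leq2H^4$ and $E=E(r;0,t)$.
\begin{itemize}
\item[(i)] We have $|W-W^0|\leq PEw$, $|W|\leq PE|\xi_3|$, and $Z_{W_n}\leq PE$.
\item[(ii)] If $t\geq s_0$, then $|W|\leq PEw$, and $W(\cdot,t)$ has Lipschitz constant at most $PG$ on $\RR^3$.
\item[(iii)] In the variables of level $n$, $|W_n-W_n^0-\cH\cA_nW_n|\leq o(1)w$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\xi_h$ with $\xi_2\neq0$, and let $f$ solve $\partial_tf+|\xi|^\alpha f=Rg_t*(M_3f)+h$. We multiply Duhamel's formula by $M_3V_{\rho(\xi_h)}$ and integrate in $\xi_3$, as in the derivation of \eqref{eq:K}. Gronwall's inequality then gives
\begin{align}
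\int M_3\tilde f(t)\,d\xi_3\leq CE(r;0,t)\int M_3|f(0)|\,d\xi_3+C\int_0^tE(r;s,t)\int M_3\tilde h(s)\,d\xi_3\,ds. \label{eq:fiber}
\end{align}
The same holds with $|f|,|h|$ in place of $\tilde f,\tilde h$.

In particular $\int M_3\tilde Wd\xi_3\leq PE$. Since $t\leq P$, we have
\begin{align*}
\int_0^te^{-(1-\delta)(t-s)|\xi|^\alpha}E(r;0,s)\,ds\leq E\int_0^te^{-(1-\delta)(t-s)(|\xi|^\alpha-r^\alpha)}ds\leq PE\jb\xi^{-\alpha}.
\end{align*}
Inserting this in $W-W^0=R\cH(g_t*(M_3W))$ gives the first bound in (i), and with \eqref{eq:mom} also the third. When we differentiate this formula in $\xi_3$, the derivative falls on $g_s$ or on the heat multiplier. Hence $|\partial_3W|\leq PE$, and the second bound follows because $W$ is odd.

The first claim in (ii) follows from (i). For $\xi_2\neq0$, the function $f=\nabla_hW$ solves the equation above with
\begin{align*}
|f(0)|\leq P|\xi_3|,\qquad h=-W\nabla_h|\xi|^\alpha+Rg_t*(W\nabla_hM_3).
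\end{align*}
By (i), \eqref{eq:M1} and \eqref{eq:mom} we have $|h|\leq PE\jb\xi^{\alpha-1}$. Then \eqref{eq:fiber} gives $\int M_3|f|d\xi_3\leq PE\leq PG$, and Duhamel's formula gives $|\nabla_hW|\leq PG+P|\xi|e^{-t|\xi|^\alpha}$. Also $W-W^0\to0$ as $\xi_2\to0$, by (i) and \eqref{eq:mom}. So $W$ is continuous across $\xi_2=0$, and (ii) follows.

For (iii), observe that $M_3W$ is bounded, and continuous away from $\xi_3=0$. The function $\cA_nW_n$ is an average over $|\zeta_h|\leq\eps$ of Riemann sums, of mesh $1/m_n\leq\eps$, for
\begin{align*}
R\int g(\zeta_3)e^{-t|\zeta|^\alpha}(M_3W)(\xi-\zeta,t)\,d\zeta_3.
\end{align*}
Therefore $h=\cA_nW_n-Rg_t*(M_3W)$ is $o(1)$ on bounded sets of $\xi$. It is supported in $(9H)^{-1}\leq r\leq9H$ and satisfies $\tilde h\leq PG$. Since \eqref{eq:heat} gains a factor $|\xi|^{-\alpha}$ and $\alpha>1$, we conclude that $|\cH h|\leq o(1)w$.
\end{proof}

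The total flux generated by the dipole is
\begin{align*}
\Phi=\int_{s_0}^{2H^4}\!\!\int_{(2H)^{-1}\leq|\xi_h|\leq2H}M_3W^2\,d\xi\,dt.
\end{align*}
It does not depend on $\eps$ or $m_0$, and $\Phi\leq PG^2$ by Lemma~\ref{lem:W}. The matching lower bound is proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:Phi}
We have $\Phi\geq G^2/P$.
\end{lemma}

\subsection{Non-linear transfer between layers}

Let $F_*=\lambda^{5-\alpha}/\Phi$ be the fixed point of \eqref{eq:rec}, and let $A=F_*G$ be the corresponding peak amplitude. By Lemma~\ref{lem:Phi},
\begin{align}
\lambda^{\alpha-5}A^2\leq PF_*,\qquad A^2\leq P\lambda^4F_*,\qquad A\leq P\lambda^4G^{-1}. \label{eq:A}
\end{align}
Let $\cC$ be the convex set of pairs $(F,v)$, with $F=(F_n)_{n\geq0}$ and $v\in X$, such that
\begin{align}
\tfrac12F_*\leq F_n\leq2F_*,\qquad|v-F_nW_n|\leq\lambda^{-\nu/2}Aw\ \mbox{ on }\cD_n,\qquad|v|\leq G^{1/4}F_*w\ \mbox{ off }\cD. \label{eq:C}
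\end{align}
For such pairs $\|v\|\leq PA\leq1$. We write $v_n=v{\bf1}_{\cD_n}$ and define, in the original variables,
\begin{align*}
\cF_n(v)=m_n^{5-\alpha}\int_0^T\sum_kM_3(k)|v_{n+1}(k,t)|^2dt.
\end{align*}
This is the strength of the dipole which layer $n+1$ passes to layer $n$.

The point of the next lemma is that the relative error $\lambda^{-\nu/2}$ in \eqref{eq:C} affects the strength of the dipole to first order, but its shape only to second order.

\begin{lemma}\label{lem:flux}
Let $(F,v)\in\cC$. In the variables of level $n$, with $\phi_n(t)=\sum'M_3|v_n|^2$, we have
\begin{align}
\tilde{B(v_n,v_n)}\leq PA^2|\xi|,\qquad|B(v_n,v_n)+\xi_3\phi_n|\leq PA^2|\xi|\big(\lambda^{-\nu}+|\xi|^{1/2}\big). \label{eq:flux}
\end{align}
Moreover,
\begin{align}
\big|\cF_n(v)-F_{n+1}^2/F_*\big|\leq P\lambda^{-\nu/2}F_*. \label{eq:Fn}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $s_0\leq t\leq2H^4$. All functions below are supported where $(8H)^{-1}\leq|\zeta_h|\leq8H$. On this set $|M(\zeta)|\leq P$ for $|\zeta_3|\geq1$, while $\sum'_{|\zeta_3|\leq1}|M|\leq P$ by \eqref{eq:M3}. Since $\tilde v_n\leq PA\jb\zeta^{-1}$, the Cauchy--Schwarz inequality gives $\tilde{J(v_n,v_n)}\leq PA^2$. This proves the first bound in \eqref{eq:flux}, and the second for $|\xi|\geq1$.

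Let $|\xi|\leq1$. By \eqref{eq:J0}, we must estimate $J(v_n,v_n)(\xi)-J(v_n,v_n)(0)$. Put $f=F_nW_n$ and $e=v_n-f$. Outside $\cD_n$ we have $|f|\leq PG^{1/8}F_*w$, by Lemmas~\ref{lem:gain} and \ref{lem:W}. Hence $|e|\leq\lambda^{-\nu/2}Aw$ everywhere. We split
\begin{align*}
J(v_n,v_n)=J(e,e)+J(v_n,f)+J(f,e).
\end{align*}
The first term is at most $P\lambda^{-\nu}A^2$. The second has Lipschitz constant at most $PA^2$, by Lemma~\ref{lem:W}(ii). For the third, \eqref{eq:M1} and Lemma~\ref{lem:W} give $|Mf|\leq PA$ and $|\nabla(Mf)|\leq PA(1+|\zeta_3|^{-1})$. Using the latter bound if $|\xi|\leq|\zeta_3|/2$ and the former otherwise, we get
\begin{align*}
|(Mf)(\xi-\zeta)-(Mf)(-\zeta)|\leq PA|\xi|^{1/2}\big(1+|\zeta_3|^{-1/2}\big).
\end{align*}
Summing against $|e(\zeta)|$ gives at most $PA^2|\xi|^{1/2}$. This proves \eqref{eq:flux}.

Finally, $M_3W^2$ is continuous and decays exponentially, so its Riemann sums converge. Thus
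\begin{align*}
\Big|\int\phi_n\,dt-F_n^2\Phi\Big|\leq P\lambda^{-\nu/2}A^2+o(1).
\end{align*}
In the variables of level $n+1$ we have $\cF_n(v)=\lambda^{\alpha-5}\int\phi_{n+1}dt$, and \eqref{eq:Fn} follows from \eqref{eq:A}.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $(F,v)\in\cC$ and $f=Q(v,v)+\cR(v)$. Then
\begin{align*}
|\cS f-\cF_n(v)W_n|\leq\lambda^{-\nu/2}Aw\ \mbox{ on }\cD_n,\qquad|\cS f|\leq G^{1/4}F_*w\ \mbox{ off }\cD.
\end{align*}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:bil}, Lemma~\ref{lem:R} and \eqref{eq:A}, we have $\|f\|\leq P\lambda^4F_*$. The second claim follows from Proposition~\ref{prop:lin}(i), since $P\lambda^4\leq\lambda^5\leq G^{1/8}$.

For the first claim we use the variables of level $n$. Since $\cS$ is causal, only times $t\leq2H^4$ matter. Write $\cF=\cF_n(v)\leq5F_*$ and $f_{n'}=Q(v_{n'},v_{n'})$. For $n'<n$, the function $f_{n'}$ vanishes at these times. We have $\cS f-\cF W_n=\cS h$, where $h=f-\cF(W_n-\cH\cA W_n)$ has norm bounded independently of $\eps$, $m_0$ and $n$. We split $h=h_1+\dots+h_5$, with
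\begin{gather*}
h_1=f-\sum_{n'}f_{n'}-\cF(W_n-W_n^0-\cH\cA_nW_n),\qquad h_2=f_n,\qquad h_3=\sum_{n'\geq n+2}f_{n'},\\
h_4=f_{n+1}-\cF W_n^0,\qquad h_5=\cF\,\cH(\cA-\cA_n)W_n.
\end{gather*}
We estimate their contributions to the constants $z_i$ of Proposition~\ref{prop:lin}(ii). So let $(4H)^{-1}\leq r\leq4H$.

\emph{The term $h_1$.} The $v_{n'}$ have disjoint supports in time. Hence every term of $Q(v,v)-\sum f_{n'}$ has a factor supported off $\cD$. By Lemmas~\ref{lem:R} and \ref{lem:W}(iii), $|h_1|\leq(PAG^{1/4}F_*+o(1))w$. This contributes at most $\lambda^{-1}F_*$ to $z_1$.

\emph{The term $h_2$.} It vanishes for $t<s_0$, so it gives $z_2=P\lambda^4F_*$. Note that $G^{-\vartheta}z_2=P\lambda^{-1}F_*$.

\emph{The term $h_3$.} For $n'>n$, we rescale the first bound in \eqref{eq:flux} and use \eqref{eq:heat} and \eqref{eq:A}. This gives
\begin{align}
\tilde f_{n'}\leq P\lambda^{(\alpha-5)(n'-n)}A^2|\xi|\leq P\lambda^{(\alpha-5)(n'-n-1)}F_*|\xi|. \label{eq:fn}
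\end{align}
By \eqref{eq:mom}, $h_3$ contributes at most $P\lambda^{-2}F_*$ to $z_1$.

\emph{The term $h_4$.} By \eqref{eq:fn} we always have $\tilde h_4\leq PF_*|\xi|$, which gives $z_3=PF_*$. Now let $t\geq\tau$. The source $B(v_{n+1},v_{n+1})$ is supported in times $s\leq\tau$. By \eqref{eq:flux} and \eqref{eq:A}, it equals $-\xi_3$ times a non-negative function of $s$ with integral $\cF$, up to an error whose $L^1$ norm in time is at most $PF_*|\xi|(\lambda^{-\nu}+|\xi/\lambda|^{1/2})$. If $\tau|\xi|^\alpha\leq1$, then $W^0=-\xi_3e^{-t|\xi|^\alpha}$, and replacing $e^{-(t-s)|\xi|^\alpha}$ by $e^{-t|\xi|^\alpha}$ costs a relative error $C\tau|\xi|^\alpha\leq P|\xi/\lambda|^{1/2}$. If $\tau|\xi|^\alpha\geq1$, then $1\leq P|\xi/\lambda|^{1/2}$. In both cases
\begin{align*}
\tilde h_4\leq PF_*|\xi|\big(\lambda^{-\nu}+|\xi/\lambda|^{1/2}\big).
\end{align*}
By \eqref{eq:mom}, this contributes at most $P\lambda^{-\nu}F_*$ to $z_1$.

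\emph{The term $h_5$.} By \eqref{eq:others} we have $\int_0^{2H^4}(a-a_n)\,dt\leq P\lambda^{-\nu}$. We use \eqref{eq:K}, \eqref{eq:near} and $Z_{W_n}\leq PE$, and recall that the far levels contribute $o(1)$. This gives $Z_{h_5}\leq P\lambda^{-\nu}F_*E(r;0,t)+o(1)$, so that $z_4=P\lambda^{-\nu}F_*$.

Proposition~\ref{prop:lin}(ii) now yields $|\cS h-h|\leq P\lambda^{-\nu}Aw$ on $\cD_n$. The function $h$ obeys the same bound there. Indeed, $|f|+\cF|W_n^0|\leq P\lambda^4F_*w$ on $\cD_n$, the term $h_5$ is controlled by \eqref{eq:pt2}, and the rest is $o(1)w$. Since $P\lambda^{-\nu}\leq\lambda^{-\nu/2}$, the lemma is proven.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\bar F\in[F_*/2,2F_*]$. For $(F,v)\in\cC$ and $f=Q(v,v)+\cR(v)$, define $(F',v')$ by
\begin{align*}
F_0'=\bar F,\qquad F_{n+1}'=F_{n+1}\Big(\frac{F_n}{\cF_n(v)}\Big)^{1/2},\qquad v'=\cS f+\sum_{n\geq0}\big(F_n'-\cF_n(v)\big)W_n{\bf1}_{\cD_n}.
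\end{align*}
By \eqref{eq:Fn}, $F_{n+1}'$ equals $(F_nF_*)^{1/2}$ up to a relative error $P\lambda^{-\nu/2}$, so it lies in $[F_*/2,2F_*]$. By Lemma~\ref{lem:transfer}, $(F',v')\in\cC$.

The set $\cC$ is non-empty, closed and convex in the Fr\'echet space $\RR^{\mathbb N}\times\prod_kL^1_{\rm loc}([0,T))$. The map is continuous. To see this, pass to a subsequence converging for a.e.\ $t$, and apply dominated convergence to $\cF_n$, $Q$, $\cR$, and each term of the series for $\cS$. Next, $\cS f=\cH h$ with $|h(k,t)|\leq C_k(1+\sum_nd_n(t))$ uniformly on $\cC$, and $\sum_nd_n$ is integrable. So the functions $\cS f(k,\cdot)$ are equicontinuous for each $k$. The correction term in $v'$ has bounded coefficients, and for each $k$ involves at most one $n$. Hence the image of $\cC$ is relatively compact, and the Schauder--Tychonoff theorem provides a fixed point.

At a fixed point $\cF_n(v)=F_n=F_n'$ for all $n\geq0$, so the correction term vanishes. Thus $v=\cS f$, which is \eqref{eq:v}. Therefore $u=b_*+b+v\in X$ solves \eqref{eq:F} with the datum \eqref{eq:datum}. This datum does not depend on $\bar F$. On the other hand $\cF_0(v)=\bar F$, so different values of $\bar F$ give different solutions.

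Each $u(k,\cdot)$ is continuous on $[0,T)$, and $|u|\leq\|u\|w$. So $\Th=i\sum ue^{ik\cdot x}$ is a classical solution for $t>0$, and is analytic in $x$. For $p'>1$,
\begin{align*}
\sum_kw(k,0)^{p'}\leq C\sum_{k_h}\jb{k_h}^{1-(4-\alpha)p'},
\end{align*}
which is finite when $p'>3/(4-\alpha)$. By dominated convergence and the Hausdorff--Young inequality, $\Th\in C([0,T);L^p)$ for $2\leq p<3/(\alpha-1)$. This range contains $p=2$ because $\alpha<5/2$. The energy equality and the weak formulation hold on $[t_0,t]$ for $t_0>0$, and we let $t_0\to0$. Hence $\Th$ is a Leray--Hopf solution with equality in \eqref{eq:energy}.

Finally, odd trigonometric polynomials are dense in the odd functions of $H^s$, and $\Th_0\to\Th_*$ in $H^s$ as $m_0\to\infty$. The choice $\Th_*=0$ gives small data with $T=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Choose $s<5/2-2\gamma$ with $H^s\subset L^p$. Let $\Th^\pm$ be two of the solutions given by Theorem~\ref{thm:main}, and choose $T'<T$ so that they differ on $[0,T']$. For large $j$, the functions $\Th^\pm(\cdot+1/j)$ are classical solutions with analytic data. They converge to $\Th^\pm$ in $C([0,T'];L^p)$.
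\end{proof}

\appendix
\section{The unstable profile and the growth of a dipole}\label{sec:app}

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
Take any even, non-zero $0\leq g^0\in C_c^\infty$ with the required support, and let $\cL^0_\rho$ be the associated self-adjoint operators. Since $p_\rho*p_\rho=\pi p_{2\rho}$, their Hilbert--Schmidt norms satisfy
\begin{align*}
\|\cL_\rho^0\|_{HS}^2=\pi\int(g^0)^2p_{2\rho}\,dx.
\end{align*}
This tends to zero as $\rho\to0$ and as $\rho\to\infty$. So the $\cL_\rho^0$ form a relatively compact family of compact operators, and we may normalize $g^0$ so that $\max_\rho\|\cL_\rho^0\|=\|\cL^0_{\rho_*}\|=1$. The kernel is non-negative and invariant under reflection. Hence $\cL^0_{\rho_*}f_0=f_0$ for an even unit vector $f_0\geq0$.

To pass from an even to an odd function, we repeat the profile at distant points in physical space. Fix an integer $J>2/\delta$, and for large $L$ set
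\begin{align*}
g(x)=g^0(x)\sum_{|j|<J}\Big(1-\frac{|j|}J\Big)e^{ijLx}.
\end{align*}
The sum is a Fej\'er kernel, so $g\geq0$. If $U_j$ denotes multiplication by $e^{ijLx}$, then
\begin{align*}
\cL_\rho=\sum_{|j|<J}\Big(1-\frac{|j|}J\Big)U_j\cL_\rho^0U_j^*.
\end{align*}
For $j\neq0$ we have $U_j\to0$ weakly as $L\to\infty$, and so $\|\cL_\rho^0U_j\cL_\rho^0\|\to0$ uniformly in $\rho$. Expanding the $n$-th power of $\cL_\rho$ gives $\limsup_L\sup_\rho\|\cL_\rho\|^n\leq2J$ for every $n$. Therefore $\limsup_L\sup_\rho\|\cL_\rho\|\leq1$.

The odd function $f=\sin(Lx)f_0$ satisfies $\|f\|^2\to1/2$ and $\langle\cL_{\rho_*}f,f\rangle\to(1-1/J)/2$. We take $L$ large and multiply $g$ by $1-\delta/2$. This gives (ii) and the bound $\|\cL_\rho\|\leq1$.

Now let $\mathcal T_\rho f=g*(p_\rho f)$ and $V_\rho=\sum_{j\geq0}(1+\delta)^{-j}\mathcal T_\rho^j1$. For $j\geq1$,
\begin{align*}
\mathcal T_\rho^j1=g*\big(p_\rho^{1/2}\cL_\rho^{j-1}p_\rho^{1/2}\big),\qquad\mbox{so that}\qquad\|\mathcal T_\rho^j1\|_{C^1}\leq\pi\|g\|_{C^1}.
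\end{align*}
Since $\mathcal T_\rho V_\rho=(1+\delta)(V_\rho-1)$, we obtain \eqref{eq:V}. The operators $\mathcal T_\rho$ are uniformly bounded on $C_b(\RR)$ and continuous in $\rho$. For $f\in C_b(\RR)$, the function $\mathcal T_\rho f$ converges uniformly to $\pi f(0)g$ as $\rho\to0$, and to $0$ as $\rho\to\infty$. So $\rho\mapsto V_\rho$ extends continuously to $[0,\infty]$, and is uniformly continuous.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Phi}]
In this proof $\eta_R$ denotes quantities which tend to zero as $R\to\infty$ with $\delta$ fixed, and $\|\cdot\|$ is the norm of $L^2(\RR)$. Let $p=p_{\rho_*}$. For $0\leq t\leq t_*+1$, consider the compact self-adjoint operator $\cL(t)f=p^{1/2}g_t*(p^{1/2}f)$ on odd functions.

We have $0\leq e^{-t}g-g_t\leq O(\delta)g$. By positivity of the kernels, $\|\cL(t)-e^{-t}\cL(0)\|=O(\delta)$. So Proposition~\ref{prop:profile}(ii) shows that the top eigenvalue of $\cL(t)$ satisfies
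\begin{align}
\omega(t)\geq e^{-t}-O(\delta)>0. \label{eq:omega}
\end{align}
Let $\psi$ be a corresponding eigenfunction. Then $f=p^{1/2}\psi$ solves $\omega(\rho_*^2+x^2)f=\rho_*\,g_t*f$. Since $g_t$ has compact support, iterating this identity shows that $f$ and $\psi$ decay rapidly, uniformly in $t$. The Fourier transform of $f$ solves a linear second order ODE with smooth coefficients, and vanishes at the origin. It is therefore determined by its derivative there. We conclude that $\omega(t)$ is simple, and that
\begin{align}
\int x\,p^{1/2}\psi\,dx\neq0. \label{eq:nondeg}
\end{align}
We may thus choose real unit eigenfunctions $\psi_t$, of class $C^1$ in $t$, with \eqref{eq:nondeg} positive at $t=0$. There is also a constant $0<c_0<\min\omega$ such that $\cL(t)\leq\omega(t)-c_0$ on $\psi_t^\perp$.

Choose $\xi_h^*$ with $|\xi_h^*|=y_*R^{1/(\alpha-1)}$ and $\rho(\xi_h^*)=\rho_*$. Let $|\xi_h-\xi_h^*|\leq1$; all estimates below are uniform in this disc. With $r=|\xi_h|$ and $\rho=\rho(\xi_h)$, we have $\varphi_1(r)=1$ and
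\begin{align*}
\rho=\rho_*+\eta_R,\qquad Rr=N(y_*+\eta_R),\qquad r^\alpha=N(y_*^\alpha+\eta_R).
\end{align*}
The function $\bar p=M_3/r=\rho/(\rho^2+\xi_3^2+\xi_3^4/r^2)$ is at most $Cp$, and converges uniformly to $p$. The function $\Lambda=(|\xi|^\alpha-r^\alpha)/(Rr)$ satisfies $0\leq\Lambda\leq C\jb{\xi_3}^3/r$.

Put $Y=-e^{tr^\alpha}\bar p^{1/2}(W-W^0)$, and use the fast time $\sigma=Rrt$. Then $Y(0)=0$, and \eqref{eq:W} becomes
\begin{align*}
\frac{dY}{d\sigma}=\bar p^{1/2}g_t*(\bar p^{1/2}Y)-\Lambda Y+h,\qquad h=\bar p^{1/2}g_t*\big(\bar p\,\xi_3\,\varphi_2(\xi_3/\lambda)e^{-\sigma\Lambda}\big).
\end{align*}
The first operator on the right differs from $\cL(t)$ by $\eta_R$ in norm. Since $\bar p|\xi_3|\leq1/2$, we have $\|h\|\leq C_1$ for a constant $C_1$ independent of $R$. For bounded $\sigma$, dominated convergence and \eqref{eq:nondeg} give
\begin{align*}
\langle h,\psi_t\rangle\to\int x\,p\ g*(p^{1/2}\psi_0)\,dx=\omega(0)\int x\,p^{1/2}\psi_0\,dx=:h_0>0.
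\end{align*}

Write $Y=\beta\psi_t+Y^\perp$ with $Y^\perp\perp\psi_t$. We have $\Lambda\geq0$, $\|\Lambda\psi_t\|=\eta_R$, and $\|d\psi_t/d\sigma\|=\eta_R$. Therefore
\begin{align*}
\Big|\frac{d\beta}{d\sigma}-\omega\beta-\langle h,\psi_t\rangle\Big|\leq\eta_R\|Y\|,\qquad\frac d{d\sigma}\|Y^\perp\|\leq(\omega-c_0)\|Y^\perp\|+C_1+\eta_R\|Y\|.
\end{align*}
For any fixed $\sigma_1$, these inequalities give
\begin{align*}
\beta(\sigma_1)=h_0\,\frac{e^{\omega(0)\sigma_1}-1}{\omega(0)}+\eta_R,\qquad\|Y^\perp(\sigma_1)\|\leq C_1\sigma_1e^{(\omega(0)-c_0)\sigma_1}+\eta_R.
\end{align*}
So we may fix $\sigma_1$, independently of $R$, such that for large $R$ the vector $Y(\sigma_1)$ lies in the region
\begin{align*}
\beta\geq\frac{4C_1}{\min\{\delta,c_0\}},\qquad\|Y^\perp\|\leq\beta.
\end{align*}
In this region $d\beta/d\sigma\geq(\omega-\frac12\min\{\delta,c_0\})\beta>0$. Where $\|Y^\perp\|=\beta$, we have $d\|Y^\perp\|/d\sigma<(\omega-c_0/2)\beta$. Hence $Y$ stays in the region, and \eqref{eq:omega} gives
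\begin{align*}
\log\beta\geq Rr\big(1-e^{-t}-O(\delta)\big)-C\qquad\mbox{for }t_*\leq t\leq t_*+\delta.
\end{align*}
For these times and large $R$, it follows that
\begin{align*}
\int M_3(W-W^0)^2d\xi_3=re^{-2tr^\alpha}\|Y\|^2\geq\exp\Big(2N\big(y_*(1-e^{-t_*})-y_*^\alpha t_*-O(\delta)\big)\Big)=G^2/P.
\end{align*}
On the other hand, $\int M_3(W^0)^2d\xi_3\leq P$ by \eqref{eq:mom}. The set $\{|\xi_h-\xi_h^*|\leq1,\ t_*\leq t\leq t_*+\delta\}$ lies in the region of integration that defines $\Phi$. Integrating over it proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D.~Albritton, E.~Bru\'e, and M.~Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}. Ann. of Math. \textbf{196} (2022), 415--455.

\bibitem{CFMS} \'A.~Castro, D.~Faraco, F.~Mengual, and M.~Solera, \emph{Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation}. arXiv:2502.10274.

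\bibitem{CP} M.~P.~Coiculescu and S.~Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}. arXiv:2503.14699.

\bibitem{FRV} S.~Friedlander, W.~Rusin, and V.~Vicol, \emph{On the supercritically diffusive magnetogeostrophic equations}. Nonlinearity \textbf{25} (2012), 3071--3097.

\bibitem{FRVs} S.~Friedlander, W.~Rusin, and V.~Vicol, \emph{The magneto-geostrophic equations: a survey}. arXiv:1302.0925.

\bibitem{FS} S.~Friedlander and A.~Suen, \emph{Solutions to a class of forced drift-diffusion equations with applications to the magneto-geostrophic equations}. arXiv:1705.06417.

\bibitem{FV1} S.~Friedlander and V.~Vicol, \emph{Global well-posedness for an advection-diffusion equation arising in magneto-geostrophic dynamics}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011), 283--301.

\bibitem{FV2} S.~Friedlander and V.~Vicol, \emph{On the ill/well-posedness and nonlinear instability of the magneto-geostrophic equations}. Nonlinearity \textbf{24} (2011), 3019--3042.

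\bibitem{FV3} S.~Friedlander and V.~Vicol, \emph{Higher regularity of H\"older continuous solutions of parabolic equations with singular drift velocities}. J. Math. Fluid Mech. \textbf{14} (2012), 255--266.

\bibitem{HQSZ} T.~Y.~Hou, X.~Qin, P.~Song, and W.~Zhang, \emph{A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations}. arXiv:2611.06117.

\bibitem{HWY} T.~Y.~Hou, Y.~Wang, and C.~Yang, \emph{Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation}. arXiv:2509.25116.

\bibitem{IV} P.~Isett and V.~Vicol, \emph{H\"older continuous solutions of active scalar equations}. Ann. PDE \textbf{1} (2015), Art.~2.

\bibitem{JS} H.~Jia and V.~\v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?} J. Funct. Anal. \textbf{268} (2015), 3734--3766.

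\bibitem{LJS} Y.~Le~Jan and A.-S.~Sznitman, \emph{Stochastic cascades and 3-dimensional Navier--Stokes equations}. Probab. Theory Related Fields \textbf{109} (1997), 343--366.

\bibitem{LR} P.~G.~Lemari\'e-Rieusset, \emph{Une remarque sur l'analyticit\'e des solutions milds des \'equations de Navier--Stokes dans $\RR^3$}. C. R. Acad. Sci. Paris S\'er. I \textbf{330} (2000), 183--186.

\bibitem{LT} M.~Liao and Z.~Tan, \emph{Nonuniqueness of Leray--Hopf weak solutions to the three-dimensional viscous primitive equations}. arXiv:2612.43105.

\bibitem{MS} F.~Mengual and M.~Solera, \emph{Sharp nonuniqueness for the forced 2D Navier--Stokes and dissipative SQG equations}. arXiv:2601.00331.

\bibitem{Moffatt} H.~K.~Moffatt, \emph{Magnetostrophic turbulence and the geodynamo}. IUTAM Symposium on Computational Physics and New Perspectives in Turbulence, Springer, 2008, 339--346.

\bibitem{Palasek} S.~Palasek, \emph{Non-uniqueness in the Leray--Hopf class for a dyadic Navier--Stokes model}. arXiv:2407.06179.

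\bibitem{Shv} R.~Shvydkoy, \emph{Convex integration for a class of active scalar equations}. J. Amer. Math. Soc. \textbf{24} (2011), 1159--1174.

\bibitem{Vishik} M.~Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II}. arXiv:1805.09426, arXiv:1805.09440.

\end{thebibliography}

\end{document}
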